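\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\e{\varepsilon}
\def\pa{\partial}
\def\vt{\vartheta}
\def\vphi{\varphi}
\def\bF{\mathbf F}
\def\bG{\mathbf G}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\m{\mathfrak m}
\def\nb{\nabla_{\!\beta}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Surface roughness and null controllability]{Failure of null controllability for the heat equation in an insulated three-dimensional Lipschitz domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded Lipschitz domain in $\R^3$ in which the heat equation with Neumann boundary conditions is not null controllable in any time, even if the control acts everywhere outside an arbitrarily small neighborhood of one boundary point. The boundary carries locally periodic grooves, designed to guide a {\it surface wave} whose frequency grows without bound. The same construction shows that Burq's exponential resolvent bound fails for a {\it star-shaped} sound-hard Lipschitz obstacle in $\R^3$.
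\end{abstract}

\maketitle

\section{Introduction}

Null controllability is a basic property of heat conduction. The temperature of a smooth bounded body can be driven exactly to zero, in any time, by a source confined to any open part of the body. This was proved by Lebeau and Robbiano \cite{LR} and by Fursikov and Imanuvilov \cite{FI}. It results from a competition between two effects. Modes with eigenvalue above $\Lambda$ are damped by the factor $e^{-\Lambda t}$. A combination of modes with eigenvalue below $\Lambda$ keeps at least a fraction $e^{-C\sqrt\Lambda}$ of its norm in the control region; this is the {\it spectral inequality} \cite{JL,LZ}.

The regularity of the boundary enters through the second effect, and much work has gone into lowering it. For Dirichlet conditions, Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} proved the spectral inequality in Lipschitz domains that are locally star-shaped. B\'arcena-Petisco \cite{BP} obtained null controllability in domains with a cylindrical part bounded by a Lipschitz graph. Both Dirichlet and Neumann conditions were treated for $W^{2,\infty}$ boundaries by Burq and Moyano \cite{BM}, and with boundary observations by Chen, Liu and Liu \cite{CLL}. None of these results covers a general Lipschitz domain, where the spectral inequality is taken as a hypothesis \cite{AEWZ,CLL}. There is a parallel question in scattering theory. Burq \cite{Burq} proved that the cut-off resolvent outside any smooth obstacle grows at most exponentially in the wavenumber. For star-shaped sound-soft obstacles it decays, with no smoothness assumption \cite{CM}.

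In this paper we ask whether a thermally insulated Lipschitz body $\Omega\subset\R^3$ can always be controlled. The temperature solves
\begin{equation}\label{heat}
\pa_tv-\Delta v=g\,\chi_\omega\ \text{ in }(0,T)\times\Omega,\qquad \pa_\nu v=0\ \text{ on }(0,T)\times\pa\Omega,
\end{equation}
where $\omega\subset\Omega$ is the control region and $g$ is the control. Solutions of the free equation are analytic in the interior, so unique continuation holds and \eqref{heat} is approximately controllable. Any obstruction to null controllability must be quantitative.

\vskip 0.3cm

Our main result is that the answer is negative. For every $q>1$ we find a Lipschitz domain in which \eqref{heat} is not null controllable and the spectral inequality fails even with $\sqrt\Lambda$ replaced by $\Lambda^q$. Both facts come from a Neumann eigenfunction above a Lipschitz graph that decays like $\exp(-|x|^b)$, with $b$ as large as we wish. This eigenfunction also yields a star-shaped sound-hard obstacle whose resolvent grows faster than exponentially.

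Our construction has parallels with the analysis of rough ferromagnetic films by Morini and Slastikov \cite{MS}. They consider periodic roughness whose amplitude and period are comparable to the thickness of the layer. In this regime the profile affects the effective behavior at leading order, through a periodic cell problem, and can serve as a design parameter. Moreover, the long-range field of the surface charges becomes {\it local}, because the charges cancel at large distances, and this allows the slow variables to be frozen. We use no theorem of \cite{MS}, but we follow it in treating roughness as a design parameter, with the penetration depth of a surface wave in place of the thickness. Here the cancellation is not automatic and we enforce it: given a source near the wall, we find a change of the profile that cancels its long-range field.

Several other ingredients are classical. Periodic Neumann walls are known to carry surface waves \cite{BS,LM}, and we find them by the symmetry argument of \cite{ELV}. Fast decay is obtained by passing to higher and higher modes, as in the examples of Pli\'s \cite{Plis}, Miller \cite{Miller} and Meshkov \cite{Meshkov}. Small interior errors are removed by duality from a Carleman estimate \cite{Hor}, and the final iteration is that of Graves \cite{Graves}. In \cite{Meshkov,Miller,Plis} the coefficients are adapted to the solution, whereas we may only move the boundary. Also, in three dimensions the wall has just one direction transverse to the direction of decay, so we cannot switch between modes oscillating in independent variables. We show instead that the number of grooves can be doubled by a continuous deformation of the profile, during which a surface wave is always present.

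\vskip 0.3cm

Section~\ref{sec2} contains the precise statements and Section~\ref{sec3} the proofs. We deform the periodic profiles in Section~\ref{sub:prof} and solve the linearized problem over a periodic wall in Section~\ref{sub:cell}. Section~\ref{sub:weight} introduces the weight that prescribes the decay. These ingredients are combined in Section~\ref{sub:film} to produce an exact eigenfunction, from which the main results are deduced in Section~\ref{sub:end}.

\section{Formulation of the problem and main results}\label{sec2}

We write $x=(x',x_3)\in\R^2\times\R$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. A Lipschitz domain is one that is locally, after a rotation, the region above a Lipschitz graph. For such a domain $\Omega$, let $A$ be the Neumann Laplacian, defined by the form $\int_\Omega|\nabla v|^2$ on $H^1(\Omega)$.

Equation \eqref{heat} is {\it null controllable} from $\omega$ in time $T$ if for every initial datum in $L^2(\Omega)$ there is $g\in L^2((0,T)\times\omega)$ such that $v(T)=0$. By the usual duality, this is equivalent to the existence of $C$ such that
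\begin{equation}\label{obs}
\|e^{-TA}v\|^2_{L^2(\Omega)}\le C\int_0^T\|e^{-tA}v\|_{L^2(\omega)}^2\,dt\qquad\text{for all }v\in L^2(\Omega).
\end{equation}

\begin{theorem}\label{th:main}
For every $q>1$ there is a bounded Lipschitz domain $\Omega\subset\R^3$, with $0\in\pa\Omega$, such that the following holds for every $\rho>0$ and every measurable $\omega\subset\Omega\setminus B(0,\rho)$.
\begin{itemize}
\item[i)] (Controllability) There is no $T>0$ for which \eqref{heat} is null controllable from $\omega$.
\item[ii)] (Spectral inequality) There are $\Lambda_j\to\infty$ and nonzero linear combinations $e_j$ of eigenfunctions of $A$ with eigenvalues at most $\Lambda_j$ such that
$$
\|e_j\|_{L^2(\omega)}\le\exp(-\Lambda_j^q)\,\|e_j\|_{L^2(\Omega)}.
$$
\end{itemize}
\end{theorem}

Most of the work goes into the following statement.

\begin{theorem}\label{th:wave}
For every $b\ge2$ there are a Lipschitz function $F:\R^2\to\R$ with $F(x')\ge|x'|/2$, a number $\lambda>0$, and a real function $u\not\equiv0$ on $D=\{x_3>F(x')\}$ such that
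$$
\int_De^{|x|^b}\big(u^2+|\nabla u|^2\big)<\infty,\qquad \int_D\nabla u\cdot\nabla\eta=\lambda\int_Du\eta\quad\text{for all }\eta\in H^1(D).
$$
\end{theorem}

To state the consequence for scattering, let $\mathcal O\subset\R^3$ be a bounded Lipschitz domain with connected exterior $E=\R^3\setminus\overline{\mathcal O}$. Let $R(k)g$ be the outgoing weak solution of $-\Delta w-k^2w=g$ in $E$ with $\pa_\nu w=0$ on $\pa E$.

\begin{corollary}\label{cor:scat}
For every $q>1$ there are a star-shaped bounded Lipschitz domain $\mathcal O\subset\R^3$ and $k_j\to\infty$ such that, for every open ball $\mathcal B\supset\overline{\mathcal O}$ and all large $j$,
$$
\|R(k_j)\|_{L^2(E\cap\mathcal B)\to L^2(E\cap\mathcal B)}\ge\exp(k_j^q).
$$
\end{corollary}

\begin{remark}
The Lipschitz constants of our domains are large and depend on $q$. We make no claim about planar domains or about Dirichlet conditions.
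\end{remark}

\section{Proofs of the results}\label{sec3}

The eigenfunction is first built in a film of slowly increasing thickness, whose faces carry radial grooves. Near each point of the boundary it resembles a surface wave over a periodic wall, so we begin with these waves. Throughout, $\T=\R/2\pi\Z$, and $\vt$ is a fixed smooth function with
$$
\vt=1\text{ on }(-\infty,\tfrac14],\qquad\vt=0\text{ on }[1,\infty),\qquad-2\le\vt'\le0.
$$

\subsection{Study of the periodic profiles}\label{sub:prof}

A {\it profile} is a smooth even function $h:\T\to(-\infty,0]$. Set $\Pi_h=\{(y,n)\in\T\times\R:n>h(y)\}$. For $K>0$, a {\it $K$-wave over $h$} is a real function $\psi\in H^1(\Pi_h)$, even in $y$, such that
$$
\int_{\Pi_h}\big(K^{-2}\psi_y\eta_y+\psi_n\eta_n-\psi\eta\big)=0\qquad\text{for all }\eta\in H^1(\Pi_h).
$$
In that case $\psi(2y,n)$ is a $2K$-wave over $h(2y)$.

Let $K\in[\frac14,\frac12]$ and $m\in\{1,2,4\}$, and let $h$ have period $\pi/m$. Denote by $\Lambda^m_j(K,h)$ the $j$-th min-max value of
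\begin{equation}\label{ray}
\int_{\Pi_h}\big(K^{-2}\psi_y^2+\psi_n^2\big)\Big/\int_{\Pi_h}\psi^2
\end{equation}
among even functions with $\psi(y+\pi/m,n)=-\psi(y,n)$. Equivalently, we work on $0<y<\pi/(2m)$ and require $\psi=0$ at $y=\pi/(2m)$. The essential spectrum of this problem starts at $m^2/K^2\ge4$. Hence if $\Lambda_j^m(K,h)=1$, there is a nonzero $K$-wave over $h$. The substitution $n\mapsto n-h(y)$ shows that $\Lambda^m_j$ is continuous in $(K,h)$, with the $C^1$ topology for $h$.

Let $\mathcal G_m$ be the set of profiles of period $\pi/m$ with $h(0)<h(\pi/16)$. These sets are convex cones, and $\mathcal G_4\subset\mathcal G_2\subset\mathcal G_1$.

\begin{lemma}\label{lm:stretch}
For $g\in\mathcal G_m$ there is a unique $t=t^m_j(K,g)>0$ such that $\Lambda^m_j(K,tg)=1$. We have $\Lambda^m_j(K,tg)>1$ for smaller $t$ and $\Lambda^m_j(K,tg)<1$ for larger $t$. The function $t^m_j$ is continuous.
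\end{lemma}

\begin{proof}
After stretching the variable $n$, the quotient \eqref{ray} for $tg$ becomes
$$
\int_{\Pi_g}\big(K^{-2}\psi_y^2+t^{-2}\psi_n^2\big)\Big/\int_{\Pi_g}\psi^2 .
$$
So $\Lambda_j^m(K,tg)$ is nonincreasing in $t$. It is strictly decreasing while it lies below $m^2/K^2$, since no nonzero combination of the first $j$ eigenfunctions has $\psi_n\equiv0$. As $t\to0$ it tends to the value $m^2/K^2$ of the flat profile.

Next, take functions of $n$ alone with compact support in $(g(0),g(\pi/16))$. Restrict them to $0<y<\pi/16$ and extend them by zero to $0<y<\pi/(2m)$. They are admissible, and they show that $\Lambda^m_j(K,tg)\to0$ as $t\to\infty$. All the assertions now follow from the continuity of $\Lambda^m_j$.
\end{proof}

The next result doubles the number of grooves. We pass from the symmetry class $m=2$ to the class $m=4$ through an excited state of the class $m=1$.

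\begin{proposition}\label{prop:path}
There is a path of profiles $h_K$, $K\in[\frac14,\frac12]$, continuous in $C^\infty(\T)$, such that $h_{1/2}(y)=h_{1/4}(2y)$ and each $h_K$ carries a nonzero $K$-wave.
\end{proposition}

\begin{proof}
For $m=2,4$ let $g_m(y)=-\cos^2(my)\in\mathcal G_m$. By scaling,
\begin{equation}\label{ends}
t^4_1(\tfrac12,g_4)=t_1^2(\tfrac14,g_2).
\end{equation}
For a fixed profile only finitely many min-max values are at most $1$. We may therefore fix $j$ so large that
\begin{equation}\label{order1}
t^1_j(\tfrac14,g_2)>t^2_1(\tfrac14,g_2),\qquad t^1_j(\tfrac12,g_4)>t^4_1(\tfrac12,g_4).
\end{equation}

We claim that for $m=2,4$ and any given $K$ there is $\tilde g_m\in\mathcal G_m$ with
\begin{equation}\label{order2}
t^1_j(K,\tilde g_m)<1<t_1^m(K,\tilde g_m).
\end{equation}
Take a nonconstant profile $g$ of period $\pi/m$ that is nonincreasing on $[0,\pi/(2m)]$ and constant on $[0,\pi/16]$. Each horizontal section of $\Pi_{tg}\cap\{0<y<\pi/(2m)\}$ is an interval ending at $\pi/(2m)$. The one-dimensional Poincar\'e inequality then gives $\Lambda_1^m(K,tg)\ge m^2/K^2>1$ for all $t$. On the other hand, since $\pi/m\le\pi/2$, functions of $n$ supported in the groove $\{0<y<\pi/m,\ n<tg(0)\}$ are admissible for the class $1$. As in Lemma~\ref{lm:stretch}, they give $\Lambda^1_j(K,tg)<1$ for large $t$. For such $t$ and small $\sigma>0$, the profile $\tilde g_m=tg+\sigma g_m$ lies in $\mathcal G_m$ and satisfies \eqref{order2}.

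Choose $\tilde g_2$ for $K=\frac13$ and $\tilde g_4$ for $K=\frac25$. Let $G_K$ be the piecewise affine path with values $g_2,\tilde g_2,\tilde g_4,g_4$ at $K=\frac14,\frac13,\frac25,\frac12$. It lies in $\mathcal G_2$ throughout, and in $\mathcal G_4$ for $K\ge\frac25$. By \eqref{order1} and \eqref{order2} there are $K_1\in(\frac14,\frac13)$ and $K_2\in(\frac25,\frac12)$ such that
$$
t_1^2(K_1,G_{K_1})=t^1_j(K_1,G_{K_1}),\qquad t^1_j(K_2,G_{K_2})=t^4_1(K_2,G_{K_2}).
$$
Set $h_K=t(K,G_K)G_K$, where $t$ stands for $t_1^2$ on $[\frac14,K_1]$, for $t_j^1$ on $[K_1,K_2]$, and for $t_1^4$ on $[K_2,\frac12]$. The relation between the endpoints follows from \eqref{ends}.
\end{proof}

From now on we regard a wave over $h$ as a function on $\T\times[0,\infty)$, by composing it with $(y,n)\mapsto(y,n+h(y)\vt(n))$. Let $S_K$ be the set of $K$-waves over $h_K$ with $\sup|\psi|=1$, and put
$$
\cK=\{(K,\psi):K\in[\tfrac14,\tfrac12],\ \psi\in S_K\},\qquad\|\psi\|_*=\sup\ e^{3n/2}\sum_{|\alpha|\le2}|\pa^\alpha\psi|.
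$$
For $n\ge1$ a wave is a series in the functions $\cos(jy)\exp(-n\sqrt{j^2/K^2-1})$ with $j\ge1$; the mode $j=0$ is absent because it is not square integrable. Together with elliptic regularity, this gives $|\pa^\alpha\psi|\le C_\alpha e^{-\sqrt3\,n}$ on $\cK$. Hence $\cK$ is compact for the norm $\|\cdot\|_*$.

It may be impossible to choose the waves continuously in $K$, but an approximate choice is enough.

\begin{lemma}\label{lm:chain}
For every $\delta\in(0,1)$ there is a continuous piecewise affine map $K\mapsto(h^\delta_K,\psi^\delta_K)$ on $[\frac14,\frac12]$, with $h^\delta_K$ a profile and $\psi_K^\delta$ even in $y$, such that
$$
h^\delta_{1/2}(y)=h^\delta_{1/4}(2y),\qquad\psi^\delta_{1/2}(y,n)=\pm\psi^\delta_{1/4}(2y,n),
$$
and such that for each $K$ there is $(\kappa,\psi)\in\cK$ with
\begin{equation}\label{near}
|K-\kappa|+\|h_K^\delta-h_\kappa\|_{C^2}+\|\psi^\delta_K-\psi\|_*\le3\delta.
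\end{equation}
\end{lemma}

\begin{proof}
By compactness of $\cK$, each $\kappa$ has a neighborhood $I_\kappa$ on which $|K-\kappa|<\delta$, $\|h_K-h_\kappa\|_{C^2}<\delta$, and $S_K$ lies in the open $\delta$-neighborhood of $S_\kappa$. Take a partition $\frac14=K_0<\dots<K_l=\frac12$ such that each $[K_i,K_{i+1}]$ lies in some $I_{\kappa_i}$. Let $h^\delta_K$ interpolate the profiles $h_{K_i}$.

Pick $\psi_i\in S_{K_i}$, with $\psi_l(y,n)=\psi_0(2y,n)$. The set $S_{\kappa_i}$ is the unit sphere of a nonzero normed space, so it is connected or consists of two opposite points. Hence, after changing the sign of $\psi_{i+1}$ if necessary, we can join $\psi_i$ to $\psi_{i+1}$ by a polygonal line in the $\delta$-neighborhood of $S_{\kappa_i}$. We do this successively for $i=0,\dots,l-1$ and parametrize the $i$-th line by $[K_i,K_{i+1}]$.
\end{proof}

We extend this map continuously to all $K\ge\frac14$ by
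\begin{equation}\label{selfsim}
h^\delta_{2K}(y)=h^\delta_K(2y),\qquad\psi^\delta_{2K}(y,n)=\pm\psi^\delta_K(2y,n),
\end{equation}
with the sign given by the lemma.

\subsection{Study of the linearized problem over a periodic wall}\label{sub:cell}

A {\it model} is an element $\m=(\kappa,\psi,y_0,a)$ of the compact set $\cK\times\T\times[-1,1]$. We associate with it
$$
h(x_2)=h_\kappa(y_0+x_2/\kappa),\qquad u_\m(x)=e^{ax_1}\psi(y_0+x_2/\kappa,x_3),\qquad\mu=1-a^2.
$$
For a Lipschitz function $H\le\frac14$ on $\R^2$, let $q_H$ be the pull-back to $\R^3_+=\{x_3>0\}$ of the bilinear form
$$
\int_{\{x_3>H(x')\}}\big(\nabla v\cdot\nabla\eta-\mu v\eta\big)
$$
under the map $x\mapsto(x',x_3+H(x')\vt(x_3))$. Here and below, test functions $\eta$ are Lipschitz, have bounded support, and need not vanish on the boundary. We have $q_h(u_\m,\cdot)=0$. Linearizing this equation in both the solution and the wall gives the operator
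$$
\cL_\m(w,X)=q_h(w,\cdot)+\frac{d}{dt}\Big|_{t=0}q_{h+tX}(u_\m,\cdot).
$$
The following proposition says that a suitable displacement $X$ of the wall makes the field of any localized source short-ranged.

\begin{proposition}\label{prop:cell}
Let $f(\eta)=\int_{\R^3_+}\bF\cdot(\nabla\eta,\eta)$, where $\bF$ is a real field that vanishes for $|x'|>C_1$ and satisfies $e^{x_3}\bF\in L^2$. Then there are real $w$ and $X$ such that $\cL_\m(w,X)=f$ and, for every $M$,
\begin{equation}\label{cellest}
\big\|\langle x\rangle^Me^{-ax_1+x_3/4}(\nabla w,w)\big\|_{L^2}+\sup_{x'}\,\langle x'\rangle^M\sum_{|\alpha|\le2}|\pa^\alpha X|\le C\|e^{x_3}\bF\|_{L^2}.
\end{equation}
The constant $C$ depends on $M$ and $C_1$, but not on $\m$.
\end{proposition}

\begin{proof}
{\it Step 1: the cell operators.} Let $P=2\pi\kappa$ and $\mathcal C=(\R/P\Z)\times(0,\infty)$. For $\xi\in\R^2$ and complex functions $V(x_2,x_3)$, $W(x_2,x_3)$, $Y(x_2)$ of period $P$, put
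\begin{equation}\label{bloch}
w=e^{ax_1+i\xi\cdot x'}V,\qquad X=e^{i\xi\cdot x'}Y,\qquad\eta=e^{-ax_1-i\xi\cdot x'}W.
\end{equation}
The integrand of $\cL_\m(w,X)(\eta)$ is then independent of $x_1$ and periodic in $x_2$. We call $L_\xi(V,Y)(W)$ its integral over $\mathcal C$. With $\mathcal H_\gamma=\{V:e^{\gamma x_3}V\in H^1(\mathcal C)\}$, this defines bounded operators
$$
L_\xi:\mathcal H_\gamma\times C^2(\R/P\Z)\to(\mathcal H_{-\gamma})^*.
$$
In the variable $y_0+x_2/\kappa$ these spaces do not depend on $\m$, and $L_\xi$ is a polynomial in $\xi$ whose coefficients are continuous in $\m$.

For $x_3>1$, the operator $L_\xi(\cdot,0)$ acts on the $j$-th Fourier mode as $-\pa_3^2+\sigma_j^2$, where
$$
\sigma_j^2=(\xi_2+j/\kappa)^2-(a+i\xi_1)^2-\mu.
$$
Choose $\gamma\in(\frac12,1)$ different from all the numbers $|\operatorname{Re}\sigma_j|$. By the Fourier transform, this constant coefficient operator is invertible between the corresponding weighted spaces on the two-sided cylinder. Patching its inverse with a parametrix near $x_3=0$ shows that $L_\xi(\cdot,0)$ is Fredholm; this is the standard theory of cylindrical ends, see \cite{NP}. In particular, the range of $L_\xi$ is closed and has finite codimension.

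{\it Step 2: $L_\xi$ is onto.} Let $W\in\mathcal H_{-\gamma}$ annihilate the range, and define $\eta$ by \eqref{bloch}. In this step we view $u=u_\m$ and $\eta$ as functions on $\{x_3>h(x_2)\}$. Taking $Y=0$ shows that $\eta$, like $u$, solves $(\Delta+\mu)\eta=0$ with the Neumann condition. Both functions are smooth up to the wall.

Let $Z$ be the velocity field of the deformation induced by $X$. It equals $X\mathbf e_3$ on the wall and vanishes for $x_3\ge1$. With $\mathcal E=\nabla u\cdot\nabla\eta-\mu u\eta$, the integrand of $L_\xi(0,Y)(W)$ is
$$
\mathcal E\operatorname{div}Z-(\nabla Z+\nabla Z^T)\nabla u\cdot\nabla\eta=\operatorname{div}\big[\mathcal EZ-(Z\cdot\nabla u)\nabla\eta-(Z\cdot\nabla\eta)\nabla u\big].
$$
The field in brackets is independent of $x_1$ and periodic in $x_2$. By the divergence theorem, $\int_0^PX\mathcal E\,dx_2=0$ along the wall for every $Y$. Hence $\mathcal E=0$ on the wall.

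On the wall write $u=e^{ax_1}u_0$ and $\eta=e^{-(a+i\xi_1)x_1}\eta_0$. Let a dot denote the arclength derivative along the curve $x_3=h(x_2)$. Since $\mu+a^2=1$, the equation $\mathcal E=0$ reads
$$
\dot u_0\dot\eta_0=(1+ia\xi_1)u_0\eta_0.
$$
The periodic function $J=u_0^2|\eta_0|^2$ therefore satisfies
$$
\dot u_0\dot J=2u_0|\eta_0|^2(\dot u_0^2+u_0^2).
$$
At a positive maximum of $J$ the left side would vanish and the right side would not. Thus $J\equiv0$. By uniqueness for the Cauchy problem, $u_0\not\equiv0$. So $\eta$ has zero Cauchy data on an open part of the wall, and $W=0$.

{\it Step 3: right inverses.} We restrict to $|\xi_2|\le4$ and use on $\mathcal H_\gamma$ the norm $\|e^{\gamma x_3}(\nabla V,\langle\xi\rangle V)\|_{L^2}$. For $|\xi_1|$ large, uniformly in $\m$, we have
$$
\operatorname{Re}L_\xi(V,0)(e^{x_3}\overline V)\ge c\|V\|_{\mathcal H_{1/2}}^2.
$$
There $L_\xi(\cdot,0)$ has a uniformly bounded inverse. The $\xi$-derivatives of the inverse are uniformly bounded, because those of the operator are.

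The remaining pairs $(\m,\xi)$ form a compact set. At each of them, Step 2 gives a bounded right inverse $\mathcal R$ for some $\gamma\in(\frac12,1)$, since a finite-dimensional space of functions $Y$ suffices. Then $\mathcal R(L_\xi\mathcal R)^{-1}$ is a right inverse at all nearby pairs. A finite partition of unity, smooth in $\xi$, now gives right inverses
$$
\mathcal R_\xi:(\mathcal H_{-1})^*\to\mathcal H_{1/2}\times C^2,\qquad\|\pa_\xi^\alpha\mathcal R_\xi\|\le C_\alpha,
$$
whose second component vanishes for large $|\xi_1|$.

{\it Step 4: superposition.} Write $f(e^{-ax_1}\eta)=\int\bG\cdot(\nabla\eta,\eta)$, where $|\bG|\le C|\bF|$. Set
$$
\bG_\xi(x_2,x_3)=\sum_{j\in\Z}\int_\R(e^{-i\xi\cdot x'}\bG)(x_1,x_2+jP,x_3)\,dx_1.
$$
Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(\cdot+j)=1$. Fourier inversion gives
$$
\bG=\frac\kappa{2\pi}\int_{\R^2}\chi(\kappa\xi_2)e^{i\xi\cdot x'}\bG_\xi\,d\xi.
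$$
Let $f_\xi(W)=\int_{\mathcal C}\bG_\xi\cdot(\nabla W-i(\xi,0)W,W)$ and $(V_\xi,Y_\xi)=\mathcal R_\xi f_\xi$, and define
$$
(e^{-ax_1}w,X)=\frac\kappa{2\pi}\int_{\R^2}\chi(\kappa\xi_2)e^{i\xi\cdot x'}(V_\xi,Y_\xi)\,d\xi.
$$
Periodizing the test functions shows that $\cL_\m(w,X)=f$.

Since $\bG$ has bounded support in $x'$, Plancherel's theorem bounds every $\pa^\alpha_\xi f_\xi$ in $L^2(\{|\xi_2|\le4\};(\mathcal H_{-1})^*)$ by $C\|e^{x_3}\bF\|_{L^2}$. By Step 3 the same holds for $\pa_\xi^\alpha(V_\xi,Y_\xi)$ in $\mathcal H_{1/2}\times C^2$. Integrating by parts in $\xi$ and using Plancherel's theorem again, we bound $\langle x'\rangle^Me^{-ax_1+x_3/2}(\nabla w,w)$ in $L^2$. This controls the first term in \eqref{cellest}. The second is controlled by the same integration by parts, because $Y_\xi$ vanishes for large $|\xi_1|$. Finally, we take real parts.
\end{proof}

\subsection{Study of the weight}\label{sub:weight}

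Fix $b\ge2$. We use cylindrical coordinates $(r,y,z)$ in $\R^3$, with $y\in\T$ the angle. For $B,\tau$ large and $\theta$ small, set
$$
\Phi=\tau\Big(-\frac{r^b}b+\frac18r^{b-1}z+\frac B2r^{b-2}z^2\Big),\qquad\lambda=64\tau^2,\qquad\beta=\tau r^{b-1},
$$
and write $\nb v=(\nabla v,\beta v)$. The smooth reference film and a neighborhood of it are
$$
D_0=\{r>1,\ |z|<\theta\sqrt{r^2-1}\},\qquad\Sigma=\{r>\tfrac12,\ |z|<2\theta r\}.
$$
The boundary $\Gamma=\pa D_0$ is a hyperboloid. We parametrize its meridian by arclength as $(r(s),z(s))$, with $r(0)=1$ and $z'(s)\ge\theta/2$. Points in a uniform neighborhood of $\Gamma$ have coordinates $(s,y,n)$, where $n$ is the signed distance to $\Gamma$, positive in $D_0$. Define
$$
\vphi(s)=\Phi|_\Gamma,\qquad k(s)=\sqrt{\lambda+\vphi'(s)^2},\qquad K(s)=k(s)r(s).
$$
The eigenfunction will have amplitude $e^\vphi$ and penetration depth $1/k$.

\begin{lemma}\label{lm:weight}
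We can choose $B$ and $\theta$ so that, for all large $\tau$, the following holds with constants independent of $\tau$.
\begin{itemize}
\item[i)] In $\Sigma$ we have $\Phi\le-\tau r^b/(2b)$ and $|\nabla^2\Phi|\le C\beta$. On $\Gamma$ we have
$$
c\beta\le k\le C\beta,\qquad|k'|\le Ck,\qquad|\pa_n\Phi|\le k/4.
$$
\item[ii)] If $\beta^2e^{-\Phi}\bF\in L^2(D_0;\R^4)$, there is $w$ such that
\begin{gather*}
\int_{D_0}(\nabla w\cdot\nabla\eta-\lambda w\eta)=\int_{D_0}\bF\cdot\nb\eta\qquad\text{for all }\eta\in C_c^\infty(D_0),\\
\|\beta e^{-\Phi}\nb w\|_{L^2(D_0)}\le C\|\beta^2e^{-\Phi}\bF\|_{L^2(D_0)}.
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Fix $B$ with $B/32>12b\,4^{b+3}+2$. The function $\Phi_0=\Phi/\tau$ is homogeneous of degree $b$. At $r=1$, $z=0$ it satisfies
$$
\nabla\Phi_0=-\mathbf e_r+\tfrac18\mathbf e_z,\qquad\|\nabla^2\Phi_0-B\,\mathbf e_z\otimes\mathbf e_z\|\le2b.
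$$
Let $\Psi=\Phi-2\log\beta$. By homogeneity, for $\theta$ small and $\tau$ large we have in $\Sigma$ the first two bounds in i), the bound $|\nabla\Phi|\le\frac98\beta$, and
\begin{equation}\label{convex}
\nabla^2\Psi\ge-3b\frac\beta r\,I,\qquad\nabla^2\Psi\nabla\Psi\cdot\nabla\Psi\ge\frac B{128}\frac{\beta^3}r,\qquad\lambda+|\nabla\Psi|^2\le4^{b+3}\beta^2.
\end{equation}

Where $r^{b-1}\le\frac32$ on $\Gamma$, we have $|\nabla\Phi|\le2\tau\le k/4$. On the rest of $\Gamma$, the meridian makes an angle $O(\theta)$ with $\pm\mathbf e_r$. There $|\vphi'|=(1+O(\theta))\beta$ and $|\pa_n\Phi|=(\frac18+O(\theta))\beta$. We fix $\theta$ small enough. Since $|k'|\le|\vphi''|\le C\beta$, this proves i).

For ii), let $\eta\in C_c^\infty(\Sigma)$ and $v=e^\Psi\eta$. Then $e^\Psi(\Delta+\lambda)\eta=\mathcal Sv+\mathcal Av$, where
$$
\mathcal S=\Delta+\lambda+|\nabla\Psi|^2,\qquad\mathcal A=-2\nabla\Psi\cdot\nabla-\Delta\Psi.
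$$
Integration by parts gives
\begin{align*}
2\int\mathcal Sv\,\mathcal Av&=\int4\nabla^2\Psi\nabla v\cdot\nabla v+\big(4\nabla^2\Psi\nabla\Psi\cdot\nabla\Psi-\Delta^2\Psi\big)v^2,\\
\int\frac\beta r|\nabla v|^2&=\int\frac\beta r(\lambda+|\nabla\Psi|^2)v^2-\frac\beta r\,v\,\mathcal Sv+\frac12\Delta\Big(\frac\beta r\Big)v^2.
\end{align*}
Combining these with \eqref{convex} and the choice of $B$, we obtain
$$
\|\mathcal Sv+\mathcal Av\|_{L^2}^2\ge\frac12\|\mathcal Sv\|_{L^2}^2+\int\Big(\frac{2\beta^3}r-\frac{C\beta^2}{r^2}-\frac{C\beta}{r^3}\Big)v^2.
$$
For large $\tau$ the last integral is at least $\|\beta v\|_{L^2}^2$. Moreover,
$$
\|\nabla v\|_{L^2}^2\le C\|\beta v\|^2_{L^2}+\|\mathcal Sv\|_{L^2}\|v\|_{L^2}.
$$
Hence $\|e^\Psi\nb\eta\|_{L^2}\le C\|e^\Psi(\Delta+\lambda)\eta\|_{L^2}$.

Extend $\bF$ by zero. The Hahn--Banach theorem gives $w$ such that
$$
-\int w(\Delta+\lambda)\eta=\int\bF\cdot\nb\eta\quad\text{for }\eta\in C_c^\infty(\Sigma),\qquad\|e^{-\Psi}w\|_{L^2(\Sigma)}\le C\|e^{-\Psi}\bF\|_{L^2}.
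$$
By interior regularity, $w\in H^1_{\rm loc}(\Sigma)$. Balls of radius $2/\beta$ centered in $D_0$ lie in $\Sigma$, and $\Psi$ has bounded oscillation on them. Since $e^{-\Psi}=\beta^2e^{-\Phi}$, Caccioppoli's inequality on these balls gives the stated bound.
\end{proof}

\subsection{Study of the rough film}\label{sub:film}

We now put grooves on $\Gamma$, write down an approximate eigenfunction, and correct the function and the wall together.

{\bf Convention on constants.} In this subsection $c$ and $C$ do not depend on $\delta$ or $\tau$. We write $o(1)$ for a quantity that tends to zero as $\tau\to\infty$ with $\delta$ fixed, uniformly along $\Gamma$. We write $\e$ for any bound of the form $C\delta+o(1)$. The parameter $\tau$ is always large, depending on $\delta$.

For a Lipschitz function $H$ on $\Gamma$, let $\|H\|=\operatorname{ess\,sup}(k|H|+|\nabla H|)$. If $\|H\|\le C$ and $kH\le\frac14$, the map
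$$
\Theta_H:(s,y,n)\mapsto\big(s,y,n+H(s,y)\vt(k(s)n)\big),
$$
extended by the identity, is bi-Lipschitz from $D_0$ onto a domain $D_H$. Let $Q_H$ be the pull-back to $D_0$ of the form $\int_{D_H}(\nabla v\cdot\nabla\eta-\lambda v\eta)$. We can write
\begin{equation}\label{coeff}
Q_H(v,\eta)=\int_{D_0}\mathbf A_H\nb v\cdot\nb\eta.
\end{equation}
The matrix $\mathbf A_H$ does not depend on $H$ outside the layer $\{kn<1\}$. Inside the layer it is a smooth function of $(kH,\nabla H)$, with uniformly bounded derivatives.

Using Lemma~\ref{lm:chain} and \eqref{selfsim}, define
$$
H_0=\frac{h^\delta_{K(s)}(y)}{k(s)},\qquad U=e^{\vphi(s)}\,\psi^\delta_{K(s)}\big(y,k(s)n\big)\,\vt\big(4k(s)^{3/4}n\big),
$$
with $U$ extended by zero to $D_0$. Since $|K'|\le CK$, we have
\begin{equation}\label{H0}
H_0\le0,\qquad\|H_0\|\le C,\qquad\pa_sH_0=o(1).
\end{equation}
We want to solve $Q_{H_0+X}(U+w,\cdot)=0$. The initial error and the linearized operator are
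$$
f_0=Q_{H_0}(U,\cdot),\qquad\cL(w,X)=Q_{H_0}(w,\cdot)+\frac d{dt}\Big|_{t=0}Q_{H_0+tX}(U,\cdot).
$$

We measure errors on the scale of a single groove. A subscript $p$ on $s,y,r,k,K,\vphi$ denotes the value at $p\in\Gamma$. Let $Z_p$ be the part of the collar $\{0<n<k^{-3/4}\}$ that lies over $\Gamma\cap B(p,1/k_p)$. For functions $w$ and functionals $f$, put
\begin{align*}
[w]&=\sup_{p\in\Gamma}k_p^{1/2}e^{-\vphi_p}\|\nb w\|_{L^2(Z_p\cap\{kn<1\})},\\
\|w\|&=[w]+\|\beta^{-5}e^{-\Phi}\nb w\|_{L^2(D_0)},\\
\|f\|&=\inf_\bF\,\sup_{p\in\Gamma}k_p^{1/2}e^{-\vphi_p}\|e^{kn}\bF\|_{L^2(Z_p)}.
\end{align*}
The infimum is over all fields $\bF$ that vanish outside the collar and represent $f$, in the sense that $f(\eta)=\int\bF\cdot\nb\eta$.

Choose a discrete set $\mathcal P\subset\Gamma$ such that the balls $B(p,1/(2k_p))$, $p\in\mathcal P$, cover $\Gamma$ and the balls $B(p,c/k_p)$ are disjoint. Let $\chi_p(s,y)$ be a partition of unity on $\Gamma$, with $\chi_p$ supported in $B(p,1/k_p)$ and $|\nabla\chi_p|\le Ck_p$. We have $k\ge c\tau r$ and $r\ge c(1+|s|)$, so comparing sums with integrals gives
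\begin{equation}\label{count}
\sum_{p\in\mathcal P}k_p^{-5}=o(1),\qquad\sup_{p'\in\Gamma}\ \sum_{p\in\mathcal P,\ |p-p'|\le10k_p^{-3/4}}(1+k_p|p-p'|)^{-3}\le C.
\end{equation}

Next we introduce charts. Let $R_p=k_p^{1/4}$. On $B(p,10R_p/k_p)$ consider the map
$$
T_p=k_p\big(s-s_p,\ r_p(y-y_p),\ n\big)
$$
and its linearization $T_p^0$ at $p$, which is a similarity of ratio $k_p$. The functions $s$, $r_py$, $n$ have bounded second derivatives on this ball. Hence $|T_p-T_p^0|\le Ck_p^{-1/2}$ and $|\nabla(T_p-T^0_p)|\le Ck_p^{1/4}$. Set
$$
\Xi_p=T^0_p+\vt(k_pn)(T_p-T_p^0).
$$
Then $\Xi_p\circ T_p^{-1}$ is $o(1)$-close to the identity in $C^1$, and equals the identity for $x_3\le\frac14$. So $x=\Xi_p$ identifies a part of $D_0$ with the half-ball $\{|x|<5R_p,\ x_3>0\}$. Where $k_pn\ge1$, the map $\Xi_p$ is an exact similarity.

We transfer functions, displacements and functionals to the half-ball by
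\begin{equation}\label{hat}
\hat w=e^{-\vphi_p}w\circ\Xi_p^{-1},\qquad\hat X=k_pX\circ\Xi_p^{-1},\qquad\hat f(\eta)=k_pe^{-\vphi_p}f(\eta\circ\Xi_p).
\end{equation}
Under this change of variables, the factors $k_p^{1/2}e^{-\vphi_p}$ in our norms disappear, up to constants.

Finally we attach a model to $p$. Write $K_p=2^lK$ with $l\in\Z$ and $K\in[\frac14,\frac12)$, and take $(\kappa,\psi)$ as in \eqref{near}. Let
$$
\m_p=(\kappa,\psi,2^ly_p,a_p),\qquad a_p=\vphi'(s_p)/k_p.
$$
Observe that $1-a_p^2=\lambda/k_p^2$ exactly.

\begin{lemma}\label{lm:freeze}
The following holds on the half-ball.
\begin{itemize}
\item[i)] $\vphi=\vphi_p+a_px_1+o(1)$ and $e^{-\Phi}\le Ce^{-\vphi_p}e^{-a_px_1+x_3/4}$.
\item[ii)] $|\hat U-u_{\m_p}|+|\nabla(\hat U-u_{\m_p})|\le\e\langle x'\rangle e^{a_px_1-5x_3/4}$.
\item[iii)] The transfer of $\cL(w,X)$ differs from $\cL_{\m_p}(\hat w,\hat X)$ by a functional represented by a field that vanishes for $x_3\ge2$ and is bounded by
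$$
\e\langle x'\rangle\Big(|(\nabla\hat w,\hat w)|+e^{a_px_1}\|\hat X\|_{C^2(B(x',1))}\Big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Part i) follows from Taylor's formula and Lemma~\ref{lm:weight}~i), since the remainders are $O(k_p\cdot k_p^{-3/2})$.

As functions of $x$, the quantities
$$
k/k_p-1,\quad K(s)/K_p-1,\quad kn-x_3,\quad K_p(y-y_p)-x_2,\quad\vphi-\vphi_p-a_px_1
$$
are $o(1)$ in $C^1$. The map in Lemma~\ref{lm:chain} is Lipschitz for fixed $\delta$. We may therefore replace $K(s)$ by $K_p$ in $k_pH_0$ and in $\hat U$, with a relative $C^1$ error $o(1)$. By \eqref{selfsim}, what remains are $h^\delta_K$ and $\psi^\delta_K$ evaluated at the phase $2^ly_p+x_2/K$. By \eqref{near}, replacing them with $h_\kappa$ and $\psi$ at the phase $2^ly_p+x_2/\kappa$ gives a relative $C^1$ error $C\delta\langle x'\rangle$. For $\hat U$, relative errors are measured against $e^{a_px_1-3x_3/2}$. The cut-off in $U$ acts only where $x_3\ge cR_p$, and there $e^{-3x_3/2}=o(1)e^{-5x_3/4}$. This proves ii). It also shows that $k_pH_0$ and its gradient are within $\e\langle x'\rangle$ of those of the wall of $\m_p$.

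For $x_3\le2$, part iii) now follows from \eqref{coeff}, because $\Xi_p\circ(T_p^0)^{-1}$ is $o(1)$-close to the identity in $C^1$. The $C^2$ norm of $\hat X$ appears because $X$ is evaluated at the foot point on $\Gamma$, whose coordinate is $x'+o(1)$. For $x_3\ge2$, both functionals have the integrand $\nabla\hat w\cdot\nabla\eta-\lambda k_p^{-2}\hat w\eta$.
\end{proof}

\begin{lemma}\label{lm:f0}
We have $\|f_0\|\le\e$. If $\delta$ is small, then $c\le[U]\le\|U\|\le C$.
\end{lemma}

\begin{proof}
We have $f_0(\eta)=\sum_pf_0(\chi_p\vt(k^{3/4}n)\eta)$. In the chart at $p$, the $p$-th test function is supported in $\{|x'|\le C,\ x_3\le2R_p\}$. Recall that $f_0=\cL(U,0)$ and $\cL_{\m_p}(u_{\m_p},0)=0$. By Lemma~\ref{lm:freeze}, the $p$-th term is therefore represented in the chart by a field bounded by $\e e^{-5x_3/4}$. These fields are supported in the columns $Z_p$, which have bounded overlap. Thus $\|f_0\|\le\e$.

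The upper bound for $U$ follows from Lemma~\ref{lm:freeze} and \eqref{count}. By unique continuation and compactness, $\|\psi\|_{L^2(\T\times(0,1/2))}\ge c$ on $\cK$. This gives the lower bound.
\end{proof}

We can now invert $\cL$ approximately, by adding up the short-range solutions of Proposition~\ref{prop:cell}.

\begin{lemma}\label{lm:inverse}
There is $C_0$, independent of $\delta$ and $\tau$, such that for every $f$ with $\|f\|<\infty$ we can find $(w,X)$ with
$$
\|w\|+\|X\|\le C_0\|f\|,\qquad\|\cL(w,X)-f\|\le\e\|f\|.
$$
\end{lemma}

\begin{proof}
Assume $\|f\|=1$, and let $f_p(\eta)=f(\chi_p\eta)$ for $p\in\mathcal P$. Then $\hat f_p$ is represented by a field $\bF_p$ supported in $\{|x'|\le C,\ x_3\le2R_p\}$, with $\|e^{x_3}\bF_p\|_{L^2}\le C$. Let $(v_p,Y_p)$ be the solution of $\cL_{\m_p}(v_p,Y_p)=\hat f_p$ given by Proposition~\ref{prop:cell}. With $\zeta_p(x)=\vt(|x|/R_p)$, define $w_p$ and $X_p$ through \eqref{hat} by
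$$
\hat w_p=\zeta_pv_p,\qquad\hat X_p=\zeta_p(\cdot,0)Y_p.
$$
By \eqref{cellest} and Lemma~\ref{lm:freeze}~i), the contributions of $w_p$ and $X_p$ to the suprema at a point $p'\in\Gamma$ are at most $C(1+k_p|p-p'|)^{-3}$. Also $\|e^{-\Phi}\nb w_p\|_{L^2}\le C$. Hence \eqref{count} gives
$$
\Big\|\sum_pw_p\Big\|+\Big\|\sum_pX_p\Big\|\le C.
$$

Write $\cL(w_p,X_p)-f_p=E_p+E'_p$, where $E_p'$ is the error described in Lemma~\ref{lm:freeze}~iii) and
$$
\hat E_p=\cL_{\m_p}(\hat w_p,\hat X_p)-\hat f_p=\cL_{\m_p}(\hat w_p-v_p,\hat X_p-Y_p).
$$
The errors $E'_p$ are supported in $\{kn\le3\}$. The same summation as above, with one more power of $\langle x\rangle$ in \eqref{cellest}, gives $\|\sum_pE_p'\|\le\e$.

The errors $E_p$ reach into the interior, but they are very small. The first expression for $\hat E_p$ shows that it is supported in $\{|x|<3R_p\}$. The second, together with \eqref{cellest}, shows that it is represented by a field $\bG_p$ with
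$$
\|e^{-a_px_1+x_3/4}\bG_p\|_{L^2}\le CR_p^{-28}=Ck_p^{-7}.
$$
Multiplying test functions by a cut-off, we may assume that $\bG_p$ vanishes for $|x|\ge4R_p$. By Lemma~\ref{lm:freeze}~i) and \eqref{count}, the sum $E=\sum_pE_p$ is then represented on $D_0$ by a field $\bG$ with $\|\beta^2e^{-\Phi}\bG\|_{L^2}=o(1)$.

Lemma~\ref{lm:weight}~ii) provides $w'$ with $\|\beta e^{-\Phi}\nb w'\|_{L^2}=o(1)$ such that $E''=Q_0(w',\cdot)-E$ vanishes on test functions supported away from $\Gamma$. Here $Q_0$ is the form $Q_H$ with $H=0$. Therefore $E''(\eta)=E''(\vt(kn)\eta)$. This represents $E''$ by a field supported in $\{kn\le1\}$ and bounded by $C(|\nb w'|+|\bG|)$. Consequently
$$
\|w'\|+\|E''\|+\|(Q_{H_0}-Q_0)(w',\cdot)\|=o(1).
$$
With $w=\sum_pw_p-w'$ and $X=\sum_pX_p$ we have
$$
\cL(w,X)-f=\sum_pE'_p-E''-(Q_{H_0}-Q_0)(w',\cdot),
$$
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:exact}
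Let $N$ be a power of $2$. If $\delta$ is small and $\tau$ is large, depending on $\delta$ and $N$, there are $w$ and $X$ such that
$$
Q_{H_0+X}(U+w,\cdot)=0,\qquad\|w\|+\|X\|\le\e,\qquad U+w\not\equiv0.
$$
Moreover, $U+w$ and $H_0+X$ are even and $2\pi/N$-periodic in $y$.
\end{proposition}

\begin{proof}
Since $K(s)\ge8\tau$, the functions $U$ and $H_0$ have the stated symmetries for large $\tau$, by \eqref{selfsim}. The corresponding finite group preserves our norms and commutes with $\cL$. By averaging, we may take $(w,X)$ symmetric in Lemma~\ref{lm:inverse} whenever $f$ is symmetric.

For $\mathbf v=(w,X)$ put $\|\mathbf v\|=\|w\|+\|X\|$ and
$$
\mathcal F(\mathbf v)=Q_{H_0+X}(U+w,\cdot)=f_0+\cL\mathbf v+\mathcal N(\mathbf v).
$$
By \eqref{coeff}, the remainder $\mathcal N(\mathbf v)$ is supported in $\{kn\le1\}$. Taylor's formula and $[U]\le C$ give
$$
\|\mathcal N(\mathbf v)-\mathcal N(\mathbf v')\|\le C\rho\|\mathbf v-\mathbf v'\|\qquad\text{if }\|\mathbf v\|,\|\mathbf v'\|\le\rho\le\tfrac14.
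$$

Take $\rho=2C_0\|f_0\|$, so that $\rho\le\e$. Set $\mathbf v_0=0$ and $\mathbf v_{i+1}=\mathbf v_i-\mathbf d_i$, where $\mathbf d_i$ is given by Lemma~\ref{lm:inverse} with $f=\mathcal F(\mathbf v_i)$. As long as the iterates stay in the ball of radius $\rho$,
$$
\|\mathcal F(\mathbf v_{i+1})\|\le(\e+CC_0\rho)\|\mathcal F(\mathbf v_i)\|\le\tfrac12\|\mathcal F(\mathbf v_i)\|.
$$
By induction, $\|\mathbf d_i\|\le2^{-i}C_0\|f_0\|$. So the iterates do stay in that ball and converge to some $\mathbf v$. Passing to the limit for each fixed test function gives $\mathcal F(\mathbf v)=0$. Finally, $[U+w]\ge c-\e>0$.
\end{proof}

\subsection{Failure of controllability}\label{sub:end}

It remains to cut a narrow sector out of the film and to attach small copies of it to a flat wall.

\begin{proof}[Proof of Theorem~\ref{th:wave}]
Let $H=H_0+X$ and $u=(U+w)\circ\Theta_H^{-1}$, with $w$ and $X$ from Proposition~\ref{prop:exact}. We have $\|U+w\|<\infty$ and $\Phi\le-\tau r^b/(2b)$. So, for large $\tau$, the function $u$ has the required weighted integrability in $D_H$. It is a weak Neumann eigenfunction there.

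By \eqref{H0}, we have $|H|+|\pa_sH|\le\e$ and $|\pa_yH|\le Cr$. Recall that $z'(s)\ge\theta/2$. For $\delta$ small and $\tau$ large, the coordinate $z$ along each meridian of $\pa D_H$ therefore has $s$-derivative at least $\theta/4$. It follows that
$$
D_H=\{r>\varrho(y,z)\},\qquad|\pa_z\varrho|+\varrho^{-1}|\pa_y\varrho|\le L,
$$
with $L$ independent of $N$, $\delta$ and $\tau$. We fix $N$ large in terms of $L$, and then choose $\delta$ and $\tau$.

Let $D=D_H\cap\{0<y<\pi/N\}$. By the symmetries, $u$ restricts to a nonzero weak Neumann eigenfunction in $D$. Let $\mathbf e$ be the radial unit vector at $y=\pi/(2N)$, and let $\mathbf e'$ be any unit vector with $|\mathbf e'-\mathbf e|<1/N$. A ray that starts in $D$ with direction $\mathbf e'$ stays in the sector $0<y<\pi/N$. Along it, the radial component of $\mathbf e'$ is at least $\frac12$ and the other two components are $O(1/N)$. Near any point of the ray where $r=\varrho$, the function $r-\varrho$ thus increases at rate at least $\frac12-CL/N>0$. So the ray never leaves $D$.

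We have shown that $D$ is stable under addition of an open cone around $\mathbf e$. It is also contained in $\{x\cdot\mathbf e\ge|x|/2\}$. Hence $D$ is the region above a Lipschitz graph in the direction $\mathbf e$, and a rotation taking $\mathbf e$ to $\mathbf e_3$ completes the proof.
\end{proof}

Given $q>1$, apply Theorem~\ref{th:wave} with $b=8q+1$. For $j\ge5$ set
$$
c_j=(2^{3-j},0),\qquad F_j(x')=-2^{-j}+4^{-j}F\big(4^j(x'-c_j)\big),\qquad F_*=\min\{0,\inf_jF_j\}.
$$
The function $F_*$ is Lipschitz, and $F_*(0)=0$. The set $\{F_j<0\}$ lies in the disc of radius $2^{1-j}$ around $c_j$, and these discs are disjoint. We define
$$
\Omega=\{|x'|<1,\ F_*(x')<x_3<1\},\qquad\Omega_j=\{F_j(x')<x_3<0\}.
$$
Then $\Omega$ is a bounded Lipschitz domain, and the spikes $\Omega_j\subset\Omega$ shrink to the origin.

\begin{lemma}\label{lm:quasi}
Let $\lambda_j=16^j\lambda$ and $\epsilon_j=\exp(-\lambda_j^{2q})$. For large $j$ there is a real $v_j\in H^1(\Omega)$ that vanishes outside $\Omega_j$, has $\|v_j\|_{L^2}=1$, and satisfies
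\begin{equation}\label{quasi}
\Big|\int_\Omega(\nabla v_j\cdot\nabla\eta-\lambda_jv_j\eta)\Big|\le\epsilon_j\|\eta\|_{H^1(\Omega_j)}\qquad\text{for all }\eta\in H^1(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
The similarity $x\mapsto4^j(x-(c_j,-2^{-j}))$ maps $\Omega_j$ onto $D\cap\{x_3<2^j\}$. On $D$ let $\zeta=\vt(2^{-j}x_3)$. Testing the equation for $u$ with $\zeta\eta$ gives
$$
\int_D\big(\nabla(\zeta u)\cdot\nabla\eta-\lambda\zeta u\eta\big)=\int_D\nabla\zeta\cdot(u\nabla\eta-\eta\nabla u).
$$
Since $|x|\ge2^{j-2}$ on the support of $\nabla\zeta$, the right side is bounded in absolute value by
$$
C\exp\big(-\tfrac12\,2^{(j-2)b}\big)\|\eta\|_{H^1(D\cap\{x_3<2^j\})}.
$$
Moreover, $\|\zeta u\|_{L^2}\to\|u\|_{L^2}>0$. Let $v_j$ be $\zeta u$, rescaled to $\Omega_j$ and normalized. The rescaling costs a factor $C^j$, and \eqref{quasi} follows because $b>8q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
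For large $j$ we have $v_j=0$ on $\omega$. By \eqref{quasi},
$$
\|(1+A)^{-1/2}(A-\lambda_j)v_j\|_{L^2}\le\epsilon_j.
$$
Put $\epsilon_j'=\epsilon_j\sqrt{2+\lambda_j}$. For $\sigma\ge0$ and $0\le t\le T$,
$$
\sqrt{1+\sigma}\,|e^{-t\sigma}-e^{-t\lambda_j}|\le(1+T)\sqrt{2+\lambda_j}\,|\sigma-\lambda_j|.
$$
The spectral theorem gives $\|e^{-tA}v_j-e^{-t\lambda_j}v_j\|_{L^2}\le(1+T)\epsilon'_j$. If \eqref{obs} held, we would get $e^{-T\lambda_j}\le C\epsilon_j'$ with $C$ independent of $j$. This is false for large $j$, which proves i).

For ii), let $\Lambda_j=\lambda_j+1$, and let $e_j$ be the spectral projection of $v_j$ onto $[0,\Lambda_j]$. The spectral theorem gives $\|v_j-e_j\|_{L^2}\le\epsilon_j'$. Hence $\|e_j\|_{L^2(\omega)}\le\epsilon'_j$ and $\|e_j\|_{L^2(\Omega)}\ge1-\epsilon'_j$. The claim follows after discarding finitely many $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scat}]
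Let $M=2+\operatorname{Lip}(F_*)$ and
$$
\mathcal O=\{|x'|<1,\ -2M<x_3<F_*(x')\}.
$$
This Lipschitz domain is star-shaped with respect to $(0,0,-M)$, since $F_*+M-x'\cdot\nabla F_*\ge1$ almost everywhere in the unit disc. Its exterior $E$ contains $\Omega$, and $v_j$ extends by zero to a function in $H^1(E)$.

Let $k_j=\sqrt{\lambda_j}$ and $w_j=R(k_j)v_j$. We test the equation for $w_j$ with $v_j$, and then use \eqref{quasi} and Caccioppoli's inequality for the Neumann problem near the origin. This gives
$$
1=\int_E(\nabla w_j\cdot\nabla v_j-\lambda_jw_jv_j)\le C\epsilon_j\|w_j\|_{H^1(\Omega_j)}\le C\epsilon_jk_j\big(\|w_j\|_{L^2(E\cap\mathcal B)}+1\big).
$$
Hence $\|w_j\|_{L^2(E\cap\mathcal B)}\ge\exp(k_j^q)$ for large $j$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang and C. Zhang, Observability inequalities and measurable sets, {\it J. Eur. Math. Soc.} 16 (2014); arXiv:1202.4876.

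\bibitem{BP} J. A. B\'arcena-Petisco, Null controllability of the heat equation in pseudo-cylinders by an internal control, {\it ESAIM Control Optim. Calc. Var.} 26 (2020), article 122.

\bibitem{BS} A.-S. Bonnet-Bendhia and F. Starling, Guided waves by electromagnetic gratings and non-uniqueness examples for the diffraction problem, {\it Math. Methods Appl. Sci.} 17 (1994).

\bibitem{Burq} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, {\it Acta Math.} 180 (1998).

\bibitem{BM} N. Burq and I. Moyano, Propagation of smallness and control for heat equations, {\it J. Eur. Math. Soc.} 25 (2023).

\bibitem{CM} S. N. Chandler-Wilde and P. Monk, Wave-number-explicit bounds in time-harmonic scattering, {\it SIAM J. Math. Anal.} 39 (2008).

\bibitem{CLL} L. Chen, H. Liu and H. Liu, Boundary spectral inequalities from measurable sets on $W^{2,\infty}$ manifolds and their applications, arXiv:2608.21039.

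\bibitem{ELV} D. V. Evans, M. Levitin and D. Vassiliev, Existence theorems for trapped modes, {\it J. Fluid Mech.} 261 (1994).

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, {\it Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Graves} L. M. Graves, Some mapping theorems, {\it Duke Math. J.} 17 (1950).

\bibitem{Hor} L. H\"ormander, {\it Linear Partial Differential Operators}, Springer, 1963.

\bibitem{JL} D. Jerison and G. Lebeau, Nodal sets of sums of eigenfunctions, in {\it Harmonic Analysis and Partial Differential Equations}, University of Chicago Press, 1999.

\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, {\it Comm. Partial Differential Equations} 20 (1995).

\bibitem{LZ} G. Lebeau and E. Zuazua, Null-controllability of a system of linear thermoelasticity, {\it Arch. Rational Mech. Anal.} 141 (1998).

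\bibitem{LM} C. M. Linton and M. McIver, The existence of Rayleigh--Bloch surface waves, {\it J. Fluid Mech.} 470 (2002).

\bibitem{Meshkov} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, {\it Math. USSR-Sb.} 72 (1992).

\bibitem{Miller} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, {\it Arch. Rational Mech. Anal.} 54 (1974).

\bibitem{MS} M. Morini and V. Slastikov, Reduced models for ferromagnetic thin films with periodic surface roughness, arXiv:1705.01742.

\bibitem{NP} S. A. Nazarov and B. A. Plamenevsky, {\it Elliptic Problems in Domains with Piecewise Smooth Boundaries}, de Gruyter, 1994.

\bibitem{Plis} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, {\it Bull. Acad. Polon. Sci.} 11 (1963).

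\end{thebibliography}

\end{document}
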